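\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bX}{\mathbf{X}}

\begin{document}

\title[Vortex breakdown in an infinitely long pipe]{Vortex breakdown for 3-D axisymmetric Euler flows in an infinitely long pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the existence and uniqueness of steady vortex breakdown for the incompressible Euler system in a straight, infinitely long pipe. The incoming flow is a smooth vortex of swirl $\beta$ with uniform or wake-like axial velocity and nonincreasing Rayleigh discriminant, for example a Lamb--Oseen or Batchelor vortex. At exactly one swirl $\beta_*$ below Benjamin's critical value, the vortex opens up around a semi-infinite zone of fluid at rest. This flow is unique up to translation, and the boundary of the zone is a smooth surface. For $\beta<\beta_*$ the incoming vortex is the only solution. No smallness is assumed.
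\end{abstract}
\maketitle

\section{Introduction}
The steady motion of an inviscid incompressible fluid of unit density obeys the \emph{steady Euler system}
\begin{equation}\label{Euler}
\operatorname{div}\bu=0,\qquad \bu\cdot\nabla\bu+\nabla p=\mathbf 0,
\end{equation}
where $\bu$ is the velocity and $p$ is the pressure. In terms of the \emph{Bernoulli function} $B=p+\frac12|\bu|^2$, the second equation reads $\bu\times\operatorname{curl}\bu=\nabla B$.

\begin{definition}
A \emph{solution} of \eqref{Euler} is a locally Lipschitz pair $(\bu,p)$, with $\bu$ bounded, which satisfies \eqref{Euler} almost everywhere. A \emph{stagnation zone} is the closure of a nonempty open set in which $\bu=\mathbf 0$.
\end{definition}

When the swirl of a vortex in a pipe reaches a certain threshold, the flow along the axis comes to rest, and the vortex opens up around a body of nearly stagnant fluid. This is \emph{vortex breakdown}; see \cite{Leib}. A basic question is whether \eqref{Euler} has such a solution. Can a steady flow in a straight, infinitely long pipe be a prescribed smooth vortex far upstream and develop a stagnation zone, with no obstacle and no forcing? If so, at which swirl, and is the flow unique? We answer these questions for supercritical vortices with uniform or wake-like axial velocity and nonincreasing Rayleigh discriminant.

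The question has a long history. Benjamin \cite{Ben} introduced the critical swirl, conjugate flows and the flow force. Keller, Egli and Exley \cite{KEE} proposed that breakdown is a loss-free transition to a flow with a stagnant core, and found the end states for a Rankine vortex from the momentum balance. The transition itself was computed numerically in \cite{KEA}. Leibovich and Kribus \cite{LK} followed solitary waves numerically up to flow reversal, and Derzho and Grimshaw \cite{DG} described waves with small bubbles asymptotically. Existence theorems for solitary waves in swirling pipe flow are due to Markel \cite{Markel} and Sun \cite{Sun}. The closest work is that of Wang and Rusak \cite{WR}. They studied a variational problem in a \emph{finite} pipe with inlet and outlet conditions, allowed stagnation zones, and identified two swirl levels, which correspond to $\beta_*$ and $\beta_c$ below. For recent rigidity theorems in finite pipes, see \cite{CFZ}. To our knowledge, the existence of the transition in an infinite pipe, its uniqueness, and the regularity of its free boundary have not been proved before.

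Our starting point is the work of Bae and Yoon \cite{BY} on contact discontinuities between a swirling gas and a core at rest. They put the swirl into the background state, express the transported quantities through the radius at which a streamline enters, and pass to the limit from cut-off domains. They observe that the displacement of the streamlines acts on the radial gradients of the background. This produces a term that does not become small with the perturbation, and because of it they bound the swirl. We use the same framework for an incompressible fluid, but keep this term exactly. It turns out to drive the breakdown: at a finite swirl it creates the core at rest, which in \cite{BY} is prescribed at the entrance.

Several of our tools are known. The lifting to five dimensions is due to Ni \cite{Ni}. Stagnation zones of planar nozzle flows were treated as obstacle problems in \cite{LLSX}. Heteroclinic solutions of smooth semilinear equations in cylinders were constructed in \cite{Rab,DR}, in \cite{DR} by truncation and a Hamiltonian identity. The moving plane and sliding methods follow \cite{BN}. The main new step concerns columnar flows. In Lagrangian variables, the flow force has a positive \emph{third} derivative in suitable directions. This shows that the downstream state is unique and nondegenerate. Together with an identity that forces this state to have a stagnant core, it determines the swirl at which breakdown occurs.

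Section~\ref{S2} contains the problem and the main theorems. In Section~\ref{S3} we reduce the problem to an obstacle problem, whose solutions are classified in Theorem~\ref{thm-U}. Section~\ref{S4} treats columnar flows, and Section~\ref{S5} treats cut-off domains. In Section~\ref{S6} we prove Theorem~\ref{thm-U} and deduce the main theorems.

\section{Main theorems}\label{S2}
Let $(x,r,\theta)$ be cylindrical coordinates, and let $\mathcal N:=\{x\in\R,\ r<1\}\subset\R^3$. We write $\bu=u_x\be_x+u_r\be_r+u_\theta\be_\theta$. A flow is \emph{axisymmetric} if $u_x,u_r,u_\theta,p$ do not depend on $\theta$. It is \emph{columnar} if, in addition, they do not depend on $x$.

Fix $W,K\in C^\infty([0,1])$ with $K(0)=0$. For $\beta>0$, the background state is the columnar solution
\begin{equation*}
\bu_0:=W(r^2)\be_x+\beta\frac{K(r^2)}{r}\be_\theta,\qquad p_0:=\beta^2\int_0^{r^2}\frac{K(t)^2}{2t^2}\,dt .
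\end{equation*}
Set
\[
A:=W^2,\qquad g(s):=\frac{4K(s)K'(s)}{s}.
\]
Then $\beta^2g(r^2)=r^{-3}\partial_r(r\bu_0\cdot\be_\theta)^2$ is the Rayleigh discriminant. We assume throughout that
\begin{equation}\label{H}\tag{H}
\left\{\begin{aligned}
&W>0,\quad W'\ge0,\quad g(0)>0,\quad g\ge0,\quad g'\le 0\quad\text{on }[0,1],\\
&\text{$W$ and $g$ are not both constant.}
\end{aligned}\right.
\end{equation}
In particular, $K\ne0$ on $(0,1]$.

\begin{remark}
The conditions on $g$ hold whenever the axial vorticity $2\beta K'(r^2)$ is nonnegative, nonincreasing and not identically zero. Thus \eqref{H} covers the Batchelor vortices
\[
W(s)=1-de^{-bs},\qquad K(s)=1-e^{-bs},\qquad b>0,\quad 0\le d<1 .
\]
The case $d=0$ is the Lamb--Oseen, or Burgers, vortex.
\end{remark}

Two swirl levels enter the results. The first is Benjamin's critical swirl $\beta_c$, given by
\begin{equation}\label{def-c}
\beta_c^2:=\inf_{\phi\in H_0^1(0,1)\setminus\{0\}}\frac{\int_0^1A\phi'^2\,dy}{\frac14\int_0^1 g\phi^2y^{-1}\,dy}.
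\end{equation}
The vortex is \emph{supercritical} if $\beta<\beta_c$. For the second, let
\[
\mathcal S:=\{s\in H^1(0,1):0\le s(y)\le y,\ s(1)=1\},
\]
\begin{equation*}
D(s):=\int_0^1A(s)(s'-1)^2\,dy,\qquad N(s):=\frac12\int_0^1\!\int_{s(y)}^y g(\sigma)\Big(1-\frac\sigma y\Big)d\sigma\,dy,
\end{equation*}
and define
\begin{equation}\label{def-star}
\beta_*^2:=\inf\{D(s)/N(s): s\in\mathcal S,\ N(s)>0\}.
\end{equation}

\begin{problem}\label{Prob}
Find an axisymmetric solution $(\bu,p)$ of \eqref{Euler} in $\overline{\mathcal N}$ such that
\begin{itemize}
\item[(i)] $u_r=0$ on $\partial\mathcal N$;
\item[(ii)] $(\bu,p)\to(\bu_0,p_0)$ uniformly as $x\to-\infty$;
\item[(iii)] the particle trajectory through any point with $0<r<1$ and $\bu\neq\mathbf 0$ tends to $x=-\infty$ in backward time.
\end{itemize}
\end{problem}

Condition (iii) says that all moving fluid comes from upstream. Nothing is prescribed downstream, and neither monotonicity nor closeness to $\bu_0$ is required.

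\begin{convention}
We put $\lambda:=\beta^2$, $\lambda_*:=\beta_*^2$ and $\lambda_c:=\beta_c^2$. Positive constants $c,C$ may change from line to line. They never depend on the length of a cut-off domain.
\end{convention}

\begin{theorem}\label{main}
Assume \eqref{H}. Then $0<\beta_*<\beta_c$, and the following hold.
\begin{itemize}
\item[(a)] (Existence) For $\beta=\beta_*$, Problem~\ref{Prob} has a solution with a stagnation zone
\[
\mathcal Z=\{r<a,\ x\ge f(r)\}.
\]
Here $a\in(0,1)$, $f$ is a smooth radial function on the disc $\{r<a\}$, and $f(r)\to+\infty$ as $r\to a$. Outside $\mathcal Z$ the flow is smooth, $u_r>0$ for $0<r<1$, and $u_x>0$ on the axis. If $W$ is constant, then $u_x>0$ everywhere outside $\mathcal Z$, and $f$ is nondecreasing.
\item[(b)] (Asymptotic state) As $x\to+\infty$, this solution converges uniformly to a columnar flow that is at rest for $r\le a$. The stream function of the limit is $\int_0^{s_*(r^2)}W$, where $s_*$ is the unique minimizer in \eqref{def-star}.
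\item[(c)] (Uniqueness) For $\beta<\beta_*$, the only solution of Problem~\ref{Prob} is $(\bu_0,p_0)$. For $\beta=\beta_*$, the only other solutions are the translates of the one in (a). For $\beta_*<\beta<\beta_c$, every solution returns to $(\bu_0,p_0)$ as $x\to+\infty$.
\end{itemize}
\end{theorem}

The next theorem shows what replaces the transition when $\beta>\beta_*$.

\begin{theorem}\label{main2}
Assume \eqref{H}. For each $\beta\in(\beta_*,\beta_c)$, there is a non-columnar axisymmetric solution of \eqref{Euler} which satisfies (i) of Problem~\ref{Prob} and tends to $(\bu_0,p_0)$ as $x\to\pm\infty$. In it, $B$ and $ru_\theta$ are the same functions of the stream function as in the background state. On any given compact subset of $\{r<a\}\subset\mathcal N$, the fluid is at rest once $\beta$ is close enough to $\beta_*$.
\end{theorem}

\begin{remark}
We do not claim property (iii) for the flows in Theorem~\ref{main2}. Jet-like axial profiles, the discontinuous Rankine profile, and the range $\beta\ge\beta_c$ are not treated here.
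\end{remark}

\section{Reformulation of Problem~\ref{Prob} via the stream function}\label{S3}
Define the stream function $\Psi(x,r):=2\int_0^r u_x(x,t)\,t\,dt$, so that
\begin{equation}\label{vel}
u_x=\frac{\partial_r\Psi}{2r},\qquad u_r=-\frac{\partial_x\Psi}{2r}.
\end{equation}
In the background state $\Psi=\Psi_0(r^2)$, where $\Psi_0(y):=\int_0^yW$. Let $Q:=\Psi_0(1)$. If $0\le\Psi\le Q$, put $s:=\Psi_0^{-1}(\Psi)$. Then $\sqrt s$ is the upstream radius of the streamline, and transport from upstream gives
\begin{equation}\label{transport}
ru_\theta=\beta K(s),\qquad B=B_0(s):=\frac{A(s)}2+\lambda\frac{K(s)^2}{2s}+\lambda\int_0^s\frac{K(t)^2}{2t^2}\,dt .
\end{equation}
Note that $B_0'=WW'+\lambda g/4$. Let $\Delta^*:=\partial_x^2+\partial_r^2-r^{-1}\partial_r$. For a flow given by \eqref{vel} and \eqref{transport}, a direct computation yields
\begin{equation}\label{BH}
\bu\times\operatorname{curl}\bu-\nabla B=\frac{\nabla\Psi}{4r^2}\Big[\Delta^*\Psi-4r^2W'(s)-\lambda\frac{g(s)}{W(s)}(r^2-s)\Big].
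\end{equation}
Setting the bracket equal to zero gives the Bragg--Hawthorne equation. In terms of the displacement $\phi:=r^2-s$ and $\nabla=(\partial_x,\partial_r)$, it reads
\begin{equation}\label{eq-phi}
r\,\nabla\cdot\Big(\frac{A(s)\nabla\phi}{r}\Big)+\frac12A'(s)|\nabla\phi|^2+\lambda g(s)\phi=0 .
\end{equation}

Let $\B$ be the unit ball of $\R^4$ and $\Omega:=\R\times\B$. We write points of $\Omega$ as $\bX=(x,z)$, with $r=|z|$, and regard
\[
U:=\Psi/r^2,\qquad U_0:=\Psi_0(r^2)/r^2
\]
as functions on $\Omega$. Then $\Delta^*\Psi=r^2\Delta U$, and $U_0\ge W(0)$. We are led to the obstacle problem
\begin{equation}\label{obst}
\Delta U=h(r,U)\chi_{\{U>0\}},\qquad h(r,U):=4W'(s)+\lambda\frac{g(s)}{W(s)}\Big(1-\frac s{r^2}\Big),
\end{equation}
where $s=\Psi_0^{-1}(r^2U)$. The function $h$ is smooth in $(r^2,U)$, and
\[
\Delta U_0=h(r,U_0),\qquad h(r,0)>0,\qquad h(r,U)\ge0\quad\text{for }0\le U\le U_0.
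\]

\begin{definition}
Let $G$ be $\Omega$, $\Omega_L:=(-L,L)\times\B$, or $\B$. A \emph{solution in $G$} is a function $U$, radial in $z$, which lies in $W^{2,q}_{\rm loc}(\overline G)$ for all $q<\infty$ and satisfies \eqref{obst} a.e., with $0\le U\le U_0$ in $G$ and $U=U_0$ on $\partial G$. It is \emph{nontrivial} if $U\not\equiv U_0$. Solutions in $\B$ are called \emph{columnar}.

A nontrivial solution in $\Omega$ that tends uniformly to $U_0$ as $x\to-\infty$ is a \emph{front} if it is nonincreasing in $x$. It is a \emph{solitary wave} if, after a translation, it is even in $x$ and nondecreasing in $|x|$.
\end{definition}

\begin{theorem}\label{thm-U}
Let $0<\lambda<\lambda_c$.
\begin{itemize}
\item[(a)] A front exists if and only if $\lambda=\lambda_*$. It is unique up to translation.
\item[(b)] A solitary wave exists if and only if $\lambda>\lambda_*$.
\item[(c)] Every nontrivial solution in $\Omega$ that tends uniformly to $U_0$ as $x\to-\infty$ is a front or a solitary wave.
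\end{itemize}
\end{theorem}

We use the following known facts. See \cite{Caf}, \cite{FGS} for Lipschitz coefficients, and \cite{KN} for the last statement.

\begin{theorem}\label{Caff}
Let $U\ge0$ solve $\Delta U=F\chi_{\{U>0\}}$ in an open subset of $\R^n$, where $F$ is positive and Lipschitz. Then $U\in C^{1,1}_{\rm loc}$, and one of the following holds at each $P\in\partial\{U>0\}$.
\begin{itemize}
\item[(R)] Near $P$, the set $\partial\{U>0\}$ is a $C^{1,\alpha}$ hypersurface, with $\{U=0\}$ on one side.
\item[(S)] As $\rho\to0$, $\rho^{-2}U(P+\rho\,\cdot)$ converges in $C^1_{\rm loc}$ to a quadratic form $\Pi\ge0$ with $\Delta\Pi=F(P)$.
\end{itemize}
In case (R), if $F$ is a smooth function of $(\bX,U)$, then near $P$ the hypersurface is smooth and $U$ is smooth up to it.
\end{theorem}

\begin{lemma}\label{lem-equiv}
If $\lambda<\lambda_c$ and $(\bu,p)$ solves Problem~\ref{Prob}, then \eqref{transport} holds, and $U$ is a solution in $\Omega$ that tends uniformly to $U_0$ as $x\to-\infty$. Conversely, every solution $U$ in $\Omega$ defines through \eqref{vel} and \eqref{transport} a solution of \eqref{Euler} with $u_r=0$ on $\partial\mathcal N$.
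\end{lemma}

\begin{proof}
\textbf{1.} The locally Lipschitz functions $\Psi$, $ru_\theta$ and $B$ are annihilated by $\bu\cdot\nabla$, so they are constant along trajectories. Let $\mathcal M$ be the set of points of the strip $\{0<r<1\}$ at which $\bu\ne\mathbf 0$. A trajectory through $\mathcal M$ never meets the axis. By (iii) it comes from far upstream, where $u_x>0$. Hence (ii) gives $0<\Psi\le Q$ and \eqref{transport} on $\mathcal M$. Also $\nabla\Psi\ne0$ on $\mathcal M$, since otherwise the trajectory would be a circle.

At a point of $\partial\mathcal M$ in the strip we have $K(s)=0$, so $\Psi=0$ and $p=B_0(0)$. Both $\Psi$ and $p$ are constant on each component of the exterior of $\mathcal M$. Therefore $\mathcal M=\{\Psi>0\}$ in the strip, and \eqref{transport} holds everywhere. By \eqref{BH}, $U$ satisfies \eqref{obst} for $z\neq0$.

Since $U$ is the mean of $u_x$ over a disc, it is bounded and tends uniformly to $U_0$ as $x\to-\infty$. The axis has zero capacity in $\R^5$, so \eqref{obst} holds across it. As $U=Q$ on $\partial\Omega$, we get $U\in W^{2,q}_{\rm loc}(\overline\Omega)$.

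\textbf{2.} We show that $U\le U_0$. Let $\phi^-:=\max\{-\phi,0\}$, $\eta:=e^{-\varepsilon|x|}$ and $\xi:=\eta\phi^-$. Note that $\phi=O(r^2)$ and $\nabla\phi=O(r)$ uniformly in $x$. Test \eqref{eq-phi} with $\eta^2\phi^-/r$. Since $A'\ge0$, we obtain
\[
\iint A(s)|\nabla\xi|^2\frac{dr\,dx}{r}\le\iint\big(\lambda g(s)+\varepsilon^2A(s)\big)\xi^2\frac{dr\,dx}{r}.
\]
Where $\xi\neq0$ we have $s>r^2$, so $A(s)\ge A(r^2)$ and $g(s)\le g(r^2)$. By \eqref{def-c} with $y=r^2$ and Poincar\'e's inequality, the right side is at most $\lambda/\lambda_c+C\varepsilon^2$ times the left side. Taking $\varepsilon$ small gives $\xi=0$.

\textbf{3.} Conversely, a solution $U$ is locally $C^{1,1}$ by Theorem~\ref{Caff}, and it has a bounded gradient by Lemma~\ref{lem-basic}(i) below. We have
\begin{equation}\label{vel-U}
u_x=U+\tfrac r2\partial_rU,\qquad u_r=-\tfrac r2\partial_xU,\qquad u_\theta=\beta r\,\frac{K(s)}{r^2},
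\end{equation}
and $K(s)/r^2$ is a smooth function of $(r^2,U)$. So $\bu$ and $p=B_0(s)-\frac12|\bu|^2$ are bounded and locally Lipschitz. The right side of \eqref{BH} vanishes a.e., because $\nabla\Psi=0$ on $\{\Psi=0\}$.
\end{proof}

Let $\mathcal K$ be the set of radial $w\in U_0+H_0^1(\B)$ with $0\le w\le U_0$. For $w\in\mathcal K$ define
\[
e_\lambda(w):=\int_0^1\Big\{\frac12|\partial_rw|^2-\frac12|\partial_rU_0|^2+H(r,w)\Big\}r^3dr,\qquad H(r,w):=\int_{U_0}^wh(r,t)\,dt .
\]

\begin{lemma}\label{lem-basic}
Let $\lambda$ range over a compact subset of $(0,\infty)$.
\begin{itemize}
\item[(i)] Solutions are uniformly bounded in $W^{2,q}$ on pieces of unit length, up to the boundary. A locally uniform limit of solutions is a solution, and the convergence holds locally in $C^1$.
\item[(ii)] If two solutions satisfy $U_1\le U_2$ in an open set, then $\{U_1=U_2\}$ is open and closed in the part of this set where $U_2>0$. In particular, a nontrivial solution satisfies $U<U_0$ in the interior.
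\item[(iii)] If solutions $U_n$ converge locally uniformly to $U$, then $U_n=0$ for large $n$ on any given compact subset of the interior of $\{U=0\}$.
\item[(iv)] For a solution in $\Omega$ or $\Omega_L$, the quantity
\[
\mathcal H(U):=e_\lambda(U(x,\cdot))-\frac12\int_0^1|\partial_xU|^2r^3dr
\]
does not depend on $x$. In $\Omega_L$ we have $\mathcal H(U)\le0$. A solution in $\Omega$ that is monotone in $x$ near one end converges there in $C^1$ to a columnar solution $w$, and $e_\lambda(w)=\mathcal H(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $U-U_0$ has a bounded Laplacian and vanishes on the boundary. Apply $W^{2,q}$ estimates, after odd reflection across $x=\pm L$ if necessary. A limit $U$ satisfies the equation in $\{U>0\}$, and $\Delta U=0$ a.e.\ on $\{U=0\}$.

(ii) Near a point where $U_1=U_2>0$, both functions solve $\Delta U=h(r,U)$, so the strong maximum principle applies.

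(iii) There are $c,\varepsilon_0>0$ such that $h\ge 10c$ for $0\le U\le\varepsilon_0$. Suppose that $U_n(P)>0$ and that $U_n\le\varepsilon_0$ in the ball $\{|\bX-P|\le\rho\}$. Then $U_n-c|\bX-P|^2$ is subharmonic in the part of the ball where $U_n>0$. Hence $\max U_n\ge c\rho^2$ on the ball. This is impossible for large $n$ if $U=0$ there.

(iv) Multiply \eqref{obst} by $\partial_xU$, which vanishes on $\{U=0\}$, and integrate over $\B$. In $\Omega_L$, evaluate $\mathcal H$ at $x=L$. The last statement follows by applying (i) to translates.
\end{proof}

Up to a positive factor and an additive constant, $\mathcal H$ is the flow force $\int_0^1(p+u_x^2)r\,dr$.

Finally, we write \eqref{obst} as a fixed point problem in $G=\B$ or $G=\Omega_L$. Fix $k\ge\sup|\partial_Uh|$ for the bounded range of $\lambda$ under consideration. For $t\ge0$ and $0\le U\le U_0$, let $T_{\lambda,t}U$ be the minimizer of
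\begin{equation}\label{def-T}
\int_G\Big\{\frac12|\nabla V|^2+\frac k2V^2+\big(h(r,U)+t-kU\big)V\Big\}
\end{equation}
over all $V\in U_0+H_0^1(G)$ with $V\ge0$. This is a linear obstacle problem, and we use its standard comparison principle and regularity theory \cite{KS}. Since $h(r,U)-kU$ is nonincreasing in $U$, the map $T_{\lambda,t}$ preserves order. Also $0\le T_{\lambda,t}U\le U_0$, and $\Delta T_{\lambda,t}U$ is bounded uniformly in $U$. Because $h(r,0)>0$, the fixed points of $T_{\lambda,0}$ that are radial in $z$ are exactly the solutions in $G$.

\section{Columnar flows}\label{S4}
To $w\in\mathcal K$ we attach $\Psi(y):=yw(\sqrt y)$ and $s:=\Psi_0^{-1}(\Psi)$. The map $w\mapsto s$ is an order-preserving bijection from $\mathcal K$ onto $\mathcal S$. We have
\[
\frac12\int_0^1|\partial_rw|^2r^3dr=\int_0^1\Psi'^2dy-Q^2,\qquad \int_0^1A(y)\,dy=\int_0^1A(s)s'\,dy,
\]
\[
yH=2A(s)-2A(y)-\lambda\int_s^yg(\sigma)\Big(1-\frac\sigma y\Big)d\sigma .
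\]
These identities give
\begin{equation}\label{eDN}
e_\lambda(w)=D(s)-\lambda N(s).
\end{equation}
For a columnar solution, \eqref{obst} becomes
\begin{equation}\label{ODE}
\Psi''=R(y,\Psi)\chi_{\{\Psi>0\}},\qquad R:=W'(s)+\frac\lambda4\frac{g(s)}{W(s)}\Big(1-\frac sy\Big)\ge0 .
\end{equation}
Thus $\Psi$ is convex. It vanishes on an interval $[0,b^2]$ with $0\le b<1$, and $\Psi'>0$ on $(b^2,1]$. If $b>0$, we say that $w$ has a \emph{core} of radius $b$.

\begin{proposition}\label{prop-col}
We have $0<\lambda_*<\lambda_c$, and the following hold for $\lambda>0$.
\begin{itemize}
\item[(a)] Every nontrivial columnar solution with $e_\lambda\le0$ has a core.
\item[(b)] If $\lambda<\lambda_*$, then $e_\lambda>0$ on $\mathcal K\setminus\{U_0\}$. If $\lambda=\lambda_*$, then $e_\lambda$ has exactly one zero $w_*$ in $\mathcal K\setminus\{U_0\}$. It is a columnar solution, and we denote the radius of its core by $a$. If $\lambda>\lambda_*$, no nontrivial columnar solution has $e_\lambda=0$.
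\item[(c)] If $\lambda<\lambda_c$, there are $\kappa,\delta_0\in(0,1)$ such that
\[
\int_\B\big(|\nabla\xi|^2+\mathfrak c\,\xi^2\big)\ge\kappa\int_\B|\nabla\xi|^2
\]
in each of the following cases:
\begin{itemize}
\item[(c1)] $\xi\in H_0^1(\B)$, and $\mathfrak c\ge\partial_Uh(r,U_0)-\delta_0$ where $\xi\neq0$;
\item[(c2)] $\lambda=\lambda_*$, $\xi\in H_0^1(\{a-\delta_0<r<1\})$, and $\mathfrak c\ge\partial_Uh(r,w_*)-\delta_0$ where $\xi\ne0$.
\end{itemize}
The constants are uniform for $\lambda$ in compact subsets of $(0,\lambda_c)$.
\end{itemize}
\end{proposition}

The proof uses Lagrangian variables. Let $w$ be a columnar solution with a core of radius $b$, and let $Y:[0,1]\to[b^2,1]$ be the inverse of $s$. Multiply \eqref{ODE} by $2\Psi'=2W(s)s'$ and use $\Psi'(b^2)=0$. This gives
\begin{equation}\label{first}
\frac{A(\sigma)}{Y'(\sigma)^2}=A(\sigma)-A(0)+\frac\lambda2\int_0^\sigma g(t)\Big(1-\frac t{Y(t)}\Big)dt .
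\end{equation}
In particular, $c\sigma^{-1/2}\le Y'\le C\sigma^{-1/2}$. A change of variables in \eqref{eDN} shows that $e_\lambda(w)=E(Y)$, where
\[
E(Y):=A(0)Y(0)+\int_0^1\Big\{A\Big(\frac1{Y'}+Y'-2\Big)-\frac\lambda2g\Big(Y-\sigma-\sigma\ln\frac Y\sigma\Big)\Big\}d\sigma .
\]
The same formula holds for any element of $\mathcal K$ whose label $s$ vanishes on $[0,Y(0)]$ and is the inverse of an absolutely continuous $Y$ with $Y'\ge c$.

\begin{lemma}\label{lem-third}
Let $w$ and $Y$ be as above. Let $Z\in C([0,1])\cap C^1((0,1])$ satisfy
\[
Z\not\equiv0,\qquad Z(1)=0,\qquad -CY'\le Z'\le0 .
\]
Put $Y_\tau:=Y+\tau Z$ and $j(\tau):=E(Y_\tau)$.
\begin{itemize}
\item[(i)] We have $j'(0)=0$. Moreover, $j'''>0$ on every interval on which $Y_\tau\ge c$ and $Y_\tau'\ge cY'$.
\item[(ii)] If $j''(0)\le0$, then there is $\tilde w\in\mathcal K$ with $\tilde w\ge w$ and $e_\lambda(\tilde w)<e_\lambda(w)$.
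\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $Z'$ and $Y_\tau'$ justify differentiation under the integral sign. We find
\[
j'(0)=A(0)Z(0)+\int_0^1\Big\{\Big(A-\frac A{Y'^2}\Big)Z'-\frac\lambda2g\Big(1-\frac\sigma Y\Big)Z\Big\}d\sigma ,
\]
which vanishes by \eqref{first} and an integration by parts. This computation does not use the sign of $Z'$. Further,
\begin{align}
j''(0)&=\int_0^1\Big\{\frac{2AZ'^2}{Y'^3}-\frac\lambda2\frac{g\sigma Z^2}{Y^2}\Big\}d\sigma,\label{second}\\
j'''(\tau)&=\int_0^1\Big\{-\frac{6AZ'^3}{Y_\tau'^4}+\lambda\frac{g\sigma Z^3}{Y_\tau^3}\Big\}d\sigma .\notag
\end{align}
Since $Z'\le0\le Z$ and $Z'\not\equiv0$, we have $j'''>0$. This proves (i).

By Lemma~\ref{lem-basic}(ii) and Hopf's lemma at $r=1$, we have $y-s(y)\ge c(1-y)$ on $[b^2,1]$. That is, $Y-\sigma\ge c(1-Y)$. On the other hand, $0\le Z\le C(1-Y)$. So for small $\tau<0$ we have $\sigma\le Y_\tau\le Y$, $Y_\tau(0)>0$ and $Y_\tau'\ge Y'$. Hence $Y_\tau$ corresponds to some $\tilde w\in\mathcal K$ with $\tilde w\ge w$. If $j''(0)\le 0$, then Taylor's formula and (i) give $j(\tau)<j(0)$.
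\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-col}]
Throughout, $\phi:=y-s$, so that
\[
D=\int_0^1A(y-\phi)\phi'^2dy,\qquad N=\int_0^1\frac1{2y}\int_0^\phi g(y-t)\,t\,dt\,dy .
\]

\textbf{1.} (\emph{The threshold.}) Hardy's inequality gives $N\le CD$, so $\lambda_*>0$. Let $\phi_1>0$ be the minimizer in \eqref{def-c}. It solves $(A\phi_1')'=-\lambda_cg\phi_1/(4y)$, so $\phi_1\le Cy$. For $\phi=t\phi_1$ with small $t>0$, we have $s\in\mathcal S$, and \eqref{H} gives
\[
D\le t^2\int_0^1A\phi_1'^2\,dy,\qquad N\ge\frac{t^2}4\int_0^1\frac{g\phi_1^2}y\,dy .
\]
The second inequality is strict if $g$ is not constant. If $g$ is constant, then $A$ is not, and $\phi_1'$ has only one zero. In that case the first inequality is strict. Hence $\lambda_*<\lambda_c$.

A minimizing sequence $\phi_n$ for \eqref{def-star} is bounded in $H_0^1$, because $N$ is bounded on $\mathcal S$. Along a subsequence it converges weakly and uniformly to some $\phi$. If $\phi=0$, then
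\[
D\ge(1-o(1))\int_0^1 A\phi_n'^2\,dy,\qquad N\le\frac14\int_0^1(g+o(1))\frac{\phi_n^2}y\,dy,
\]
which would give $\lambda_*\ge\lambda_c$. So $\phi\neq0$, and the infimum is attained by lower semicontinuity.

\textbf{2.} (\emph{Proof of (a).}) Let $w$ be a nontrivial columnar solution without a core. Then $\phi>0$ on $(0,1)$, and \eqref{eq-phi} reads
\[
4y\big(A(s)\phi'\big)'+2yA'(s)\phi'^2+\lambda g(s)\phi=0\quad\text{on }(0,1).
\]
Multiply by $\phi/(4y)$, integrate, and insert the result into \eqref{eDN}. We obtain
\[
e_\lambda(w)=\int_0^1\Big\{\frac12A'(s)\phi\,\phi'^2+\frac\lambda{2y}\int_0^\phi\big[g(y-\phi)-g(y-t)\big]t\,dt\Big\}dy .
\]
Both terms are nonnegative. The second is positive wherever $g'(y)<0$. If $g$ is constant, then $A'(s(y))>0$ on some interval, and the equation shows that $\phi'\not\equiv0$ there. In either case $e_\lambda(w)>0$.

\textbf{3.} (\emph{Proof of (b).}) Let $T:=T_{\lambda,0}$ in $G=\B$, and let $w\in\mathcal K$. The function $\frac k2V^2-H(r,V)$ is convex in $V$. So, up to a positive factor and an additive constant, the functional \eqref{def-T} with $U=w$ lies above $e_\lambda$ on $\mathcal K$ and equals it at $w$. It follows that
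\begin{equation}\label{descent}
e_\lambda(Tw)<e_\lambda(w)\quad\text{unless }Tw=w .
\end{equation}
The iterates $T^n0$ increase to a columnar solution $\underline w$, which lies below every columnar solution.

\smallskip
\textbf{Claim:} \emph{A nontrivial columnar solution $w$ with $e_\lambda(w)\le0$ equals $\underline w$.}

\smallskip
Minimize $e_\lambda$ over $\{\tilde w\in\mathcal K:\tilde w\ge w\}$. There is a minimizer $w_1\neq U_0$, since we may take $w_1=w$ if the minimum is zero. We have $Tw_1\ge Tw=w$, so $w_1$ is a solution by \eqref{descent}. By (a) it has a core, and hence so does $\underline w\le w_1$.

Suppose that $\underline w\ne w_1$. Let $Y\le\underline Y$ correspond to $w_1$ and $\underline w$, and put $Z:=\underline Y-Y$. Then \eqref{first} gives $\underline Y'\le Y'$, so $-Y'\le Z'\le0$. For $0\le\tau\le1$ we have $Y_\tau'\ge\underline Y'\ge cY'$. By Lemma~\ref{lem-third}(i), $j'$ is strictly convex on $[0,1]$ and $j'(0)=0$. Also $j'(1)=0$, because $\underline Y$ satisfies \eqref{first}. Therefore $j''(0)<0$, and Lemma~\ref{lem-third}(ii) contradicts the minimality of $w_1$. So $\underline w=w_1\ge w\ge\underline w$, which proves the claim.

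For $\lambda<\lambda_*$, (b) follows from \eqref{def-star} and \eqref{eDN}. For $\lambda=\lambda_*$, the zeros of $e_\lambda$ are its minimizers on $\mathcal K$, so they are solutions by \eqref{descent}. A nontrivial one exists by Step 1, and it is unique by the claim. For $\lambda>\lambda_*$, the minimum of $e_\lambda$ is negative. It is attained at a solution, which is $\underline w$ by the claim. So $e_\lambda(\underline w)<0$, and the claim excludes nontrivial solutions with $e_\lambda=0$.

\textbf{4.} (\emph{Proof of (c).}) The first Dirichlet eigenvalue depends continuously on the potential and on the radii. So it suffices to show that it is positive for $-\Delta+\partial_Uh(r,U_0)$ in $\B$ and, when $\lambda=\lambda_*$, for $-\Delta+\partial_Uh(r,w_*)$ in $\{a<r<1\}$. The first eigenfunctions are radial.

We have $\partial_Uh(r,U_0)=4yW''/W-\lambda g/A$, with $W,g,A$ evaluated at $y=r^2$. For radial $\xi$ and $\phi:=y\xi/W$, this gives
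\[
\frac12\int_0^1\big(|\partial_r\xi|^2+\partial_Uh(r,U_0)\xi^2\big)r^3dr=\int_0^1\Big(A\phi'^2-\frac\lambda4\frac{g\phi^2}y\Big)dy ,
\]
which is positive for $\lambda<\lambda_c$ and $\xi\not\equiv0$.

In the annulus we have $0<w_*<U_0$, and $w_*$ minimizes $e_{\lambda_*}$. So the first eigenvalue is nonnegative. Suppose that it is zero, with eigenfunction $\xi>0$, and let $\Psi$, $s$, $Y$ belong to $w_*$. On $(a^2,1)$, the function $\zeta:=y\xi$ and the derivative $\Psi'$ satisfy
\[
\zeta''=(\partial_\Psi R)\zeta,\qquad \Psi'''=(\partial_\Psi R)\Psi'+\frac\lambda4\frac{g(s)s}{W(s)y^2}.
\]
Both $\zeta$ and $\Psi'$ vanish at $a^2$, and $\Psi''(a^2+)>0$. So $Z(\sigma):=(\zeta/\Psi')(Y(\sigma))$ is continuous on $[0,1]$, positive on $(0,1)$, and zero at $\sigma=1$. Integrating the derivative of the Wronskian $\Psi'\zeta'-\Psi''\zeta$ from $a^2$, we get
\[
\frac{AZ'}{Y'^3}(\sigma)=-\frac\lambda4\int_0^\sigma\frac{g(t)\,t\,Z(t)}{Y(t)^2}\,dt .
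\]
Hence $-C\sigma^{1/2}\le Z'\le0$. An integration by parts in \eqref{second} now gives $j''(0)=0$. By Lemma~\ref{lem-third}(ii), $w_*$ is not a minimizer, which is a contradiction.
\end{proof}

\section{Free boundary problems in cut-off domains}\label{S5}
\subsection{Iteration framework}
Fix $M\ge1$ and $L\ge2M$. Let $\mathcal P$ be the set of all $U\in C(\overline{\Omega_L})$ that are radial in $z$, even in $x$ and nondecreasing in $|x|$, and that satisfy $0\le U\le U_0$ in $\Omega_L$ and $U=U_0$ on $\partial\Omega_L$. This set is closed, bounded and convex. Put
\[
\mu:=\frac{W(0)}2,\qquad m(U):=\max_{z\in\overline\B}\,(U_0-U)(M,z).
\]
If $U\in\mathcal P$ and $m(U)\le\mu$, then $U\ge\mu$ for $|x|\ge M$.

\begin{proposition}\label{prop-cut}
There is $\bar\lambda>\lambda_c$, and for each $\lambda^\circ\in(0,\lambda_c)$ there is $\delta>0$, such that for all $M\ge1$ and $L\ge2M$ at least one of the following holds.
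\begin{itemize}
\item[(A)] For some $\lambda\in[\lambda^\circ,\bar\lambda]$, there is a solution $U\in\mathcal P$ with $m(U)=\mu$.
\item[(B)] For $\lambda=\lambda^\circ$, there is a solution $U\in\mathcal P$ with $m(U)<\mu$ and $\max(U_0-U)\ge\delta$.
\end{itemize}
One $\delta$ serves for all $\lambda^\circ$ in a compact subset of $(0,\lambda_c)$.
\end{proposition}

The next lemma shows that, in long domains, alternative (A) selects the swirl $\beta_*$.

\begin{lemma}\label{lem-limit}
Let $U_n$ be as in (A), with parameters $\lambda_n$, $M_n\to\infty$ and $L_n\ge2M_n$. Then $\lambda_n\to\lambda_*$, and a subsequence of $U_n(x-M_n,z)$ converges to a front.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-basic}, every subsequence has a further subsequence along which $\lambda_n\to\lambda$ and the translates converge to a solution $U$ in $\Omega$. This solution is nonincreasing in $x$, and
\[
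\max_z(U_0-U)(0,z)=\mu,\qquad \mathcal H(U)\le0 .
\]
Its limits $w_\pm$ as $x\to\pm\infty$ are columnar solutions with $e_\lambda(w_\pm)=\mathcal H(U)$. Since $w_-\ge\mu$, it has no core. So Proposition~\ref{prop-col}(a) gives $w_-=U_0$, and hence $\mathcal H(U)=0$. Now $w_+$ is nontrivial and $e_\lambda(w_+)=0$. By Proposition~\ref{prop-col}(b), $\lambda=\lambda_*$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-cut}}
We write $v:=U_0-U$.

\textbf{1.} The map $T_{\lambda,t}$ sends $\mathcal P$ into itself. Indeed, $V:=T_{\lambda,t}U$ is radial and even by uniqueness. For $0\le\ell<L$, compare $V$ with $V(2\ell-x,z)$ in $\{\ell<x<L\}$. The reflected function has larger data $h+t-kU$ and smaller boundary values, so it lies below $V$. Thus $V$ is nondecreasing in $|x|$.

The uniform bound on $\Delta V$ shows that $(\lambda,t,U)\mapsto T_{\lambda,t}U$ is compact, and uniqueness of the minimizer shows that it is continuous. We may therefore use the fixed point index $i(\cdot,\cdot)$ relative to $\mathcal P$. It is additive and homotopy invariant, and it equals $1$ for a constant map with value in the given open set \cite[Theorem 11.1]{Amann}.

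\textbf{2.} (\emph{Large swirl.}) For $0\le U\le U_0$ we have $r^2-s\le Cv$, $1-s/r^2\ge v/W(1)$ and $g(s)\ge g(r^2)$. Hence
\[
h(r,U)-h(r,U_0)\ge\big(c_1\lambda g(r^2)-C_1\big)v,
\]
where $c_1,C_1>0$ depend only on $W$. Choose $\bar\lambda>\lambda_c$ so that $-\Delta+C_1-c_1\bar\lambda g(r^2)$ has a negative first Dirichlet eigenvalue in $(0,1)\times\B$.

Let $U=T_{\bar\lambda,t}U$ with $m(U)\le\mu$. In $(M,M+1)\times\B$ we have $U>0$, so
\[
-\Delta v+\big(C_1-c_1\bar\lambda g(r^2)\big)v\ge t\ge0,\qquad v\ge0 .
\]
By the choice of $\bar\lambda$, this operator has no positive supersolution. So the strong maximum principle gives $v=0$ in this cylinder. Therefore $t=0$, and $U\equiv U_0$ by Lemma~\ref{lem-basic}(ii).

Let $\mathcal O:=\{U\in\mathcal P:m(U)<\mu\}$. We have shown that $T_{\bar\lambda,t}$ has no fixed point on $\partial\mathcal O$ for $0\le t\le1$, and none in $\mathcal O$ for $t=1$. Thus
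\begin{equation}\label{ind0}
i(T_{\bar\lambda,0},\mathcal O)=0 .
\end{equation}

\textbf{3.} (\emph{Small amplitude.}) Let $\lambda=\lambda^\circ$ and $\tilde v:=U_0-T_{\lambda,0}U$. If $\max v\le\delta$, the variational inequality for \eqref{def-T} gives
\[
-\Delta\tilde v+k\tilde v\le kv+h(r,U)-h(r,U_0)\le\big(k-\partial_Uh(r,U_0)+C\delta\big)v .
\]
The right side is nonnegative. So if $v=\tau\tilde v$ for some $\tau\in[0,1]$, then
\[
-\Delta v+\big(\partial_Uh(r,U_0)-C\delta\big)v\le0 .
\]
Choose $\delta<\mu$ with $C\delta\le\delta_0$. Multiplying by $v$ and applying case (c1) of Proposition~\ref{prop-col} on each section, we get $v=0$. The homotopy $U_0+\tau(T_{\lambda^\circ,0}U-U_0)$ now shows that
\begin{equation}\label{ind1}
i\big(T_{\lambda^\circ,0},\{U\in\mathcal P:\max v<\delta\}\big)=1 .
\end{equation}

\textbf{4.} If (A) fails, then \eqref{ind0} and homotopy in $\lambda$ give $i(T_{\lambda^\circ,0},\mathcal O)=0$. By \eqref{ind1} and additivity, there is a fixed point in $\mathcal O$ with $\max v\ge\delta$. This is (B).\qed

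\section{Free boundary problem in the infinitely long pipe}\label{S6}
\subsection{Proof of Theorem~\ref{thm-U}}
We begin with a comparison principle.

\begin{lemma}\label{lem-comp}
For $\lambda\in(0,\lambda_c)$ there is $\delta_1>0$ with the following property. Let $\Sigma$ be $\Omega$ or $\Omega\cap\{x<\ell\}$. Let $U_1,U_2$ be solutions in $\Omega$ that agree on $\partial\Sigma$, and put $\mathcal G:=\Sigma\cap\{U_1<U_2\}$. Suppose that $J$ is an interval, possibly empty, with $|\mathcal G\cap\{x\in J\}|\le\delta_1$. Suppose also that for each $x\notin J$, one of the following holds on the section of $\mathcal G$ at $x$:
\begin{itemize}
\item[(i)] $U_1\ge U_0-\delta_1$;
\item[(ii)] $\lambda=\lambda_*$, $r>a-\delta_1$, and $w_*\le U_1<U_2\le w_*+\delta_1$.
\end{itemize}
Then $\mathcal G$ is empty.
\end{lemma}

\begin{proof}
Let $d:=U_2-U_1$ in $\mathcal G$ and $d:=0$ elsewhere. In $\mathcal G$ we have $U_2>0$, so $\Delta U_2=h(r,U_2)$, while $\Delta U_1\le h(r,U_1)$. Hence
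\[
\Delta d\ge\mathfrak c\,d\quad\text{in }\mathcal G,\qquad \mathfrak c:=\frac{h(r,U_2)-h(r,U_1)}{U_2-U_1},\qquad|\mathfrak c|\le C .
\]
Test this with $e^{-2\varepsilon|x|}d$. For $\xi:=e^{-\varepsilon|x|}d\in H_0^1(\Omega)$ we obtain
\[
\int_\Omega\big(|\nabla\xi|^2+\mathfrak c\,\xi^2\big)\le\varepsilon^2\int_\Omega\xi^2 .
\]
If $\delta_1$ is small, Proposition~\ref{prop-col}(c) applies to every section with $x\notin J$. On the remaining sections, H\"older's and Sobolev's inequalities in $\R^5$ give
\[
\int_{\{x\in J\}}|\mathfrak c|\,\xi^2\le C\delta_1^{2/5}\|\xi\|_{L^{10/3}}^2\le C\delta_1^{2/5}\|\nabla\xi\|_{L^2}^2 .
\]
Therefore $(\kappa-C\delta_1^{2/5}-C\varepsilon^2)\|\nabla\xi\|_{L^2}^2\le0$, and $\xi=0$ for small $\delta_1$ and $\varepsilon$.
\end{proof}

We also need an elementary observation. Let $U_1,U_2$ be solutions in $\Omega$, and let $\Sigma'\subset\Omega$ be bounded and open. Suppose that $U_2\le U_1$ in $\Sigma'$, with strict inequality where $U_1>0$. Then
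\begin{equation}\label{meas}
\big|\Sigma'\cap\{U_1<U_2(\cdot+\tau\be_x)\}\big|\to0\quad\text{as }\tau\to0 .
\end{equation}
For the part where $U_1>0$, this follows from pointwise convergence. On the remaining part $U_2=0$, so the set lies in $\{U_2(\cdot+\tau\be_x)>0\}\setminus\{U_2>0\}$. Its measure tends to zero because translations are continuous in $L^1_{\rm loc}$.

The proof of the theorem has five steps.

\textbf{1.} (\emph{Necessary conditions.}) Fronts and solitary waves have $\mathcal H=0$. The downstream limit of a front is a nontrivial columnar solution with $e_\lambda=0$. By Proposition~\ref{prop-col}(b), $\lambda=\lambda_*$ and the limit is $w_*$.

For a solitary wave centered at $x=0$, we have $e_\lambda(U(0,\cdot))=0$ and $U(0,\cdot)\ne U_0$. So $\lambda\ge\lambda_*$. If $\lambda=\lambda_*$, then $U(0,\cdot)=w_*$ and $U\ge w_*$. Lemma~\ref{lem-basic}(ii) then gives $U=w_*$ in $\{r>a\}$, which contradicts $U\to U_0$. Hence $\lambda>\lambda_*$.

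\textbf{2.} (\emph{Existence of a front.}) Apply Proposition~\ref{prop-cut} with $\lambda^\circ=\lambda_*/2$ and $L=2M$. A solution as in (B) would satisfy $e_{\lambda^\circ}(U(0,\cdot))=\mathcal H(U)\le0$ and $U(0,\cdot)\neq U_0$. This contradicts Proposition~\ref{prop-col}(b). So (A) holds for every $M$, and Lemma~\ref{lem-limit} yields a front with $\lambda=\lambda_*$.

\textbf{3.} (\emph{Existence of solitary waves.}) Let $\lambda^\circ\in(\lambda_*,\lambda_c)$. By Lemma~\ref{lem-limit}, there is $M$ such that (A) fails for all $L\ge2M$. So (B) holds for these $L$. Letting $L\to\infty$ along a subsequence, we obtain a solution $U$ in $\Omega$ that is even in $x$ and nondecreasing in $|x|$, with
\begin{equation}\label{amp}
\max_z(U_0-U)(0,z)\ge\delta,\qquad U\ge\mu\ \text{ for }|x|\ge M,\qquad\mathcal H(U)\le0 .
\end{equation}
Its limit as $|x|\to\infty$ has no core and has $e_{\lambda^\circ}\le0$. By Proposition~\ref{prop-col}(a), this limit is $U_0$. So $U$ is a solitary wave.

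\textbf{4.} (\emph{Classification.}) Let $U$ be as in (c). Choose $R_1$ such that $U\ge U_0-\delta_1$ for $x\le-R_1$. Put $U^\ell(x,z):=U(2\ell-x,z)$ and $\Sigma_\ell:=\Omega\cap\{x<\ell\}$. Lemma~\ref{lem-comp}, with $U_1=U$ and $U_2=U^\ell$, shows that
\begin{equation}\label{mp}
U^\ell\le U\quad\text{in }\Sigma_\ell
\end{equation}
for all $\ell\le-R_1$. Let $\ell_0$ be the supremum of those $\ell'$ such that \eqref{mp} holds for all $\ell\le\ell'$. Then $U$ is nonincreasing in $x$ for $x<\ell_0$. If $\ell_0=\infty$, then $U$ is a front.

Let $\ell_0<\infty$. The set $\Sigma_{\ell_0}\cap\{U>0\}$ is connected, since each of its points is joined to the far upstream region by a ray parallel to the axis. By Lemma~\ref{lem-basic}(ii), either $U^{\ell_0}<U$ or $U^{\ell_0}=U$ throughout this set.

In the first case, \eqref{meas} shows that $\Sigma_\ell\cap\{x>-R_1\}\cap\{U<U^\ell\}$ has measure at most $\delta_1$ for $\ell$ slightly larger than $\ell_0$. Lemma~\ref{lem-comp} with $J=(-R_1,\ell)$ gives \eqref{mp} for these $\ell$, contrary to the definition of $\ell_0$. In the second case $U^{\ell_0}=U$ in all of $\Sigma_{\ell_0}$, because $0\le U^{\ell_0}\le U$. So $U$ is a solitary wave.

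\textbf{5.} (\emph{Uniqueness of the front.}) Let $U$ and $\tilde U$ be fronts, and put $\tilde U_\tau(x,z):=\tilde U(x+\tau,z)$. Both lie above $w_*$. Choose $R_1$ for $U$ as in Step 4. By Lemma~\ref{lem-basic}(iii), there is $R_2$ such that, for $x\ge R_2$,
\[
\tilde U\le w_*+\delta_1,\qquad\text{and}\qquad \tilde U=0\ \text{ if }r\le a-\delta_1 .
\]
Take $U_1=U$, $U_2=\tilde U_\tau$ and $\Sigma=\Omega$ in Lemma~\ref{lem-comp}. Condition (i) holds for $x\le-R_1$, and condition (ii) holds for $x\ge R_2-\tau$. Hence $\tilde U_\tau\le U$ for $\tau\ge R_1+R_2$.

Let $\tau_0$ be the least $\tau$ with $\tilde U_\tau\le U$. It is finite, because $\tilde U_\tau\to U_0$ as $\tau\to-\infty$. The set $\{U>0\}$ is connected. If $\tilde U_{\tau_0}\not\equiv U$, then $\tilde U_{\tau_0}<U$ on this set by Lemma~\ref{lem-basic}(ii). In that case \eqref{meas} and Lemma~\ref{lem-comp}, with $J=(-R_1,R_2-\tau_0+1)$, give $\tilde U_\tau\le U$ for some $\tau<\tau_0$. This is a contradiction, so $\tilde U_{\tau_0}=U$.\qed

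\subsection{Proof of Theorem~\ref{main}}
The inequalities $0<\beta_*<\beta_c$ are part of Proposition~\ref{prop-col}. Let $U$ be the front, and let $(\bu,p)$ be the flow given by Lemma~\ref{lem-equiv}. Since $U$ converges in $C^1$ at both ends, \eqref{vel-U} gives (ii) of Problem~\ref{Prob} and part (b). Part (c) follows from Lemma~\ref{lem-equiv} and Theorem~\ref{thm-U}. It remains to prove (a).

\textbf{1.} (\emph{Trajectories.}) In the connected set $\Omega\cap\{U>0\}$, the function $U$ is smooth, and $q:=-\partial_xU\ge0$ solves
\begin{equation}\label{lin}
\Delta q=\partial_Uh(r,U)\,q .
\end{equation}
As $q\not\equiv0$, we have $q>0$ there. By \eqref{vel-U}, $u_r>0$ where $U>0$ and $0<r<1$, and $u_x=U$ on the axis. Also $\bu=\mathbf 0$ where $U=0$.

Fix $\sigma\in(0,1)$, and let $Y$ belong to $w_*$. Where it is positive, $\Psi(\cdot,r)$ decreases strictly. So the level set $\{s=\sigma\}$ is a continuous graph $x=x_\sigma(r)$ over $\sigma<r^2<Y(\sigma)$, and $x_\sigma(r)\to-\infty$ as $r^2\downarrow\sigma$. Since $u_r>0$ on this graph, every trajectory on it tends to $x=-\infty$ in backward time. This proves (iii) of Problem~\ref{Prob}.

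\textbf{2.} (\emph{No singular points.}) Suppose that case (S) of Theorem~\ref{Caff} occurs at a point $P$. After a rotation, $P=(x_0,r_0,0,0,0)$. The linear function $\partial_x\Pi$ is nonpositive everywhere, so it vanishes. By rotational symmetry, $\Pi=cz_1^2$ if $r_0>0$, and $\Pi=c|z|^2$ if $r_0=0$. In both cases there is $\rho>0$ such that
\[
U(\bX)>0\quad\text{if }|\bX-P|<\rho\ \text{ and }\ |z_1-r_0|>\tfrac12|\bX-P| .
\]
In particular $U(x_0,z)>0$ for $0<|r-r_0|<\rho$. By monotonicity, the same holds for all $x\le x_0$. Consider the truncated cone
\[
\mathcal C:=\{|\bX-P|<\rho\}\cap\Big(\{x<x_0\}\cup\big\{|z_1-r_0|>\tfrac12|\bX-P|\big\}\Big).
\]
In $\mathcal C$, the set $\{U=0\}$ lies in $\{r=r_0\}$ and so has measure zero. Hence $\Delta U=h(r,U)$ and \eqref{lin} hold in all of $\mathcal C$. The strong maximum principle gives $q>0$ in $\mathcal C$.

The spherical section of $\mathcal C$ is a connected open subset of $\mathbb S^4$. It contains a hemisphere and also points outside the closure of that hemisphere. The first Dirichlet eigenvalue of a hemisphere is $4$. So the section has a smooth, relatively compact subdomain $\omega$ with first eigenvalue $\nu<4$ and eigenfunction $\vartheta>0$. Choose $\gamma\in(0,1)$ with $\gamma(\gamma+3)>\nu$, and set
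\[
\varphi:=|\bX-P|^\gamma\,\vartheta\Big(\frac{\bX-P}{|\bX-P|}\Big).
\]
In a sufficiently short cone over $\omega$ with vertex $P$,
\[
\Delta\varphi=\frac{\gamma(\gamma+3)-\nu}{|\bX-P|^2}\,\varphi\ge k\varphi,\qquad \Delta q\le kq .
\]
On the sides of this cone $\varphi=0$, and on its cap $q$ has a positive minimum. The maximum principle gives $q\ge c\varphi$. This is impossible, because $\gamma<1$, $q$ is Lipschitz and $q(P)=0$.

\textbf{3.} (\emph{The stagnation zone.}) By Step 2 and Theorem~\ref{Caff}, $\partial\{U>0\}\cap\Omega$ is a smooth hypersurface. Let $\mathbf n$ be its unit normal, pointing into $\{U>0\}$. Since $\nabla U=0$ on the hypersurface, we have $D^2U=h(r,0)\,\mathbf n\otimes\mathbf n$ there. Hopf's lemma for \eqref{lin} gives
\[
0<\partial_{\mathbf n}q=-h(r,0)\,\mathbf n\cdot\be_x .
\]
So the hypersurface is locally a smooth graph over $z$.

Define $f(z):=\inf\{x:U(x,z)=0\}$, with $\inf\emptyset=+\infty$. By monotonicity, $\{U=0\}=\{x\ge f(z)\}$. By the preceding paragraph, $\{f<\infty\}$ is open and $f$ is smooth on it. This set contains $\{r<a\}$ by Lemma~\ref{lem-basic}(iii), and it lies in $\{r\le a\}$ because $U\ge w_*$. Hence it equals $\{r<a\}$. Since $\{U=0\}$ is closed and $f$ is bounded below, $f\to+\infty$ as $r\to a$.

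\textbf{4.} (\emph{Uniform axial velocity.}) Let $W$ be constant. Then $U_0=W$, and $\partial_rh(r,U)\le0$ for $0\le U\le W$. The function $d:=\max\{-\partial_rU,0\}$ vanishes on the axis, on $\partial\Omega$ and on $\{U=0\}$. Where $d>0$, differentiating the equation in $r$ gives $\Delta d\ge(\partial_Uh+3r^{-2})d$. For $\xi:=e^{-|x|}d$, it follows as in Lemma~\ref{lem-comp} that
\[
\int_\Omega\big(|\nabla\xi|^2+\partial_Uh\,\xi^2\big)+3\int_\Omega\frac{\xi^2}{r^2}\le\int_\Omega\xi^2 .
\]
Since \eqref{lin} has the positive solution $q$, the first integral is nonnegative for Lipschitz functions with compact support in $\Omega\cap\{U>0\}$. It is therefore nonnegative for $\xi$, which is the $H^1$ limit of $(\xi-\varepsilon)^+$ as $\varepsilon\to0$. As $r<1$, we conclude that $d=0$. Thus $\partial_rU\ge0$, so $f$ is nondecreasing and $u_x\ge U>0$ outside $\mathcal Z$.\qed

\subsection{Proof of Theorem~\ref{main2}}
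Take the solitary waves constructed in Step 3 of the proof of Theorem~\ref{thm-U}, and the flows which they define by Lemma~\ref{lem-equiv}. Only the last assertion needs proof.

Let $U_n$ be such waves with $\lambda_n\downarrow\lambda_*$. By Lemma~\ref{lem-basic}(i), a subsequence converges to a solution $U$ in $\Omega$ which is even in $x$ and nondecreasing in $|x|$. We have $e_{\lambda_n}(U_n(0,\cdot))=0$, and the constant $\delta$ in \eqref{amp} does not depend on $n$. So $U(0,\cdot)$ is a nontrivial zero of $e_{\lambda_*}$, that is, $U(0,\cdot)=w_*$.

Then $U\ge w_*$, and Lemma~\ref{lem-basic}(ii) gives $U=w_*$ in $\{r>a\}$. In the cylinder $\{r<a\}$, the function $U$ is bounded and subharmonic, and it vanishes on the boundary. Hence $U=0$ there. The limit does not depend on the subsequence, and the assertion follows from Lemma~\ref{lem-basic}(iii).\qed

\end{document}
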